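\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\RB}{\mathbb{R}}
\newcommand{\ZB}{\mathbb{Z}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\II}{\mathrm{II}}

\title{The Godbillon-Vey invariant, dense holonomy\\ and factors of type $\III_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Godbillon-Vey class of a smooth codimension 1 foliation of a
closed manifold is carried by countably many open sets whose von Neumann
algebras are factors of type $\III_1$. On each of these sets the holonomy is
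either projective or $C^\infty$-dense among the local diffeomorphisms of a
transversal, and the algebra of the 2-jet bundle is either of type I or a
factor of type $\II_\infty$.
\end{abstract}

\section{Introduction}

In this paper we prove a structure theorem for the transverse dynamics, and for
the von Neumann algebras, of codimension 1 foliations with nonzero
Godbillon-Vey class. It sharpens Connes' theorem on the flow of weights, and it
determines the type of the semifinite algebra on which the Godbillon-Vey class
is represented by a trace.

Let $\FF$ be a smooth, transversely oriented foliation of codimension 1 on a
closed oriented manifold $M$. If $\omega$ is a 1-form defining $\FF$, then
$d\omega=\eta\wedge\omega$ for some $\eta$, and the class
$GV\in H^3(M;\RB)$ of $\eta\wedge d\eta$ depends only on $\FF$ \cite{gv}.
Thurston showed that it can vary continuously \cite{thurston}. Much subsequent
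work has asked what its nonvanishing says about the leaves. Duminy proved that
it forces a resilient leaf \cite{duminy}. Building on the localisation of $GV$
to saturated sets \cite{hh}, Hurder and Katok proved that the von Neumann
algebra of $\FF$ cannot be semifinite \cite{hk}, and Hurder and Langevin that
the holonomy expands exponentially on a set of positive measure \cite{hl}.

Connes proved that if $GV\neq0$, then the flow of weights has an invariant
probability measure which is absolutely continuous with respect to its natural
measure class \cite{connes}; see \cite{ck} for a recent account. This
conclusion is compatible with every type $\III_\lambda$, $0\leq\lambda\leq1$,
and with a diffuse centre. Connes' method passes to the bundles $J^k$ of
transverse jets, where $GV$ becomes an invariant volume on $J^2$, and hence a
trace. MacDonald and Rennie use this trace to realise the Godbillon-Vey cocycle
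as the Chern character of a semifinite spectral triple \cite{mr}, and Antonini,
Azzali and Skandalis treat it in $KK$-theory with real coefficients
\cite{aas}. One would like to know which algebras actually occur in these
constructions.

We will show that $GV$ is a sum of contributions from countably many open
saturated sets $U$, and that the von Neumann algebra of each $U$ is a
\emph{factor of type $\III_1$}. Moreover there are only three possibilities for
the holonomy on $U$. It may be projective with no flows in its closure, and
then the algebra of $J^2$ is of type I. It may be projective with all of
$\mathfrak{sl}_2(\RB)$ in its closure, and then the algebra of $J^2$ is a
factor of type $\II_\infty$. In every other case, \emph{each
orientation-preserving local diffeomorphism of a small transversal is a
$C^\infty$-limit of holonomy maps}, and all the jet bundles are uniquely
ergodic. The precise statement is Theorem \ref{main}. No analyticity,
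minimality or expansion is assumed.

The proof uses two volume preserving flows tangent to the leaves, which for the
classical homogeneous example are the geodesic and horocycle flows. The first
is familiar from the interpretation of $GV$ as a helicity \cite{ak}. It
supplies the expansion found in \cite{hl}, and open ergodic sets then come from
Sullivan's expansion argument \cite{navas,dkn}. Flows in the closure of a
pseudogroup are produced by a rescaling method going back to Nakai \cite{nakai}
and Rebelo \cite{rebelo}; see also \cite{er}. The main work is the case where
there are no such flows. Here the closest results are Ghys' construction of
invariant projective structures from the Schwarzian derivative \cite{ghys}, the
related argument of Filimonov and Kleptsyn for one-ended groups \cite{fk}, and
Deroin's classification of locally discrete expanding groups of analytic circle
diffeomorphisms \cite{deroin}. Our new ingredient is a count. The second flow
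turns one contraction of size $r$ into about $1/r$ contractions with almost the
same Schwarzian derivative, and discreteness leaves room for only finitely many
such families.

Section 2 collects the background on jets and distortion. Section 3 constructs
the two flows and the sets $U$. The structure theorem is stated and proved in
Section 4. In Section 5 we compare it with \cite{connes,mr}, and show by an
example that its operator algebraic conclusion fails in codimension 2.

\section{Background}

Throughout, $M$ is a closed oriented manifold of dimension $d\geq3$ with volume
form $\vol$, and $\FF$ is a transversely oriented $C^\infty$ foliation of
codimension 1. A finite foliated atlas gives a complete transversal $T$, which
we identify with a finite union of disjoint bounded open intervals of $\RB$,
and the holonomy pseudogroup $\Gamma$ on $T$ \cite{cc}. A saturated set
$U\subset M$ corresponds to a $\Gamma$-invariant set $T_U\subset T$. Null sets
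and ergodicity refer to Lebesgue measure, written $|\cdot|$. All embeddings of
intervals are smooth and increasing.

\subsection{Jets and the Godbillon-Vey form}

For an embedding $\gamma$ and a function $P$, put
\[
N\gamma=\frac{\gamma''}{\gamma'},\qquad
S\gamma=(N\gamma)'-\tfrac12(N\gamma)^2,\qquad
\gamma^*P=(P\circ\gamma)(\gamma')^2+S\gamma .
\]
Then $(\gamma_1\gamma_2)^*=\gamma_2^*\gamma_1^*$, and $S\gamma=0$ precisely when
$\gamma$ is a M\"obius map.

Let $J^k(T)$ be the space of $k$-jets at $0$ of embeddings into $T$, with
coordinates the derivatives $v_0,\dots,v_k$. For $k\geq1$ every local
diffeomorphism preserves the volume $v_1^{-k-1}dv_0\cdots dv_k$, since its
Jacobian matrix on $J^k$ is triangular with diagonal entries $\gamma'$. On
$J^2(T)$ we use $x=v_0$, $c=\log v_1$ and $b=v_2/v_1^2$. The volume is then
$dx\,dc\,db$, and
\begin{equation}\label{action}
\gamma\cdot(x,c,b)=\Big(\gamma(x),\ c+\log\gamma'(x),\
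\frac{b+N\gamma(x)}{\gamma'(x)}\Big).
\end{equation}
This action preserves the forms $e^{-c}dx$ and $b\,dx-dc$. It commutes with the
maps $(x,c,b)\mapsto(x,c+t,b+se^{-c})$, which act transitively on each fibre.

Fix a smooth section of the bundle of transverse 2-jets over $M$. In a foliated
chart it is a triple of functions $(x,c,b)$, and
\[
\omega=e^{-c}dx,\qquad \eta=b\,dx-dc
\]
are globally defined forms on $M$ with $d\omega=\eta\wedge\omega$. We have
$d\eta=db\wedge dx=\omega\wedge\zeta$ for a global 1-form $\zeta$ whose
restriction to the plaques is $-e^c\,db$.

Partition $M$ into finitely many Borel sets, each relatively compact in a
chart. This makes $x$, $c$ and $b$ into bounded Borel functions on $M$, and the
preimage under $x:M\to T$ of a null set is null. Let $p:[0,1]\to M$ be a
leafwise path from $y$ to $\tilde y$, with holonomy $h$ from $x(y)$ to
$x(\tilde y)$. Then
\begin{align}
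\log h'(x(y))&=\int_p\eta+c(\tilde y)-c(y),\label{hol1}\\
Nh(x(y))+b(y)-h'(x(y))\,b(\tilde y)
&=e^{-c(y)}\int_0^1\exp\Big(\int_{p|_{[0,t]}}\eta\Big)\zeta(\dot p(t))\,dt .
\label{hol2}
\end{align}
To see this, transport the jet at $y$ along $p$ by holonomy, obtaining
$(x,\bar c,\bar b)$. The quantities $\bar c-c$ and $e^{\bar c}(\bar b-b)$ are
independent of the chart and vanish at $y$. Along a plaque their differentials
are $\eta$ and $e^{\bar c-c}\zeta$ respectively.

\subsection{The von Neumann algebras}

For $U$ open and saturated, let $\WW_k(U)$ be the von Neumann algebra of the
orbit equivalence relation of $\Gamma$ on $J^k(T_U)$ \cite{fm}. Up to
amplification, $\WW_0(U)$ is the algebra of random operators on the leaves of
$U$. When almost every leaf has trivial holonomy, as for analytic foliations,
these are also the algebras of the corresponding holonomy groupoids.

We use the following standard facts. The centre of $\WW_k(U)$ is
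$L^\infty(J^k(T_U))^\Gamma$. The flow of weights of $\WW_0(U)$ is translation in
$c$ on the centre of $\WW_1(U)$. Thus $\WW_0(U)$ is a factor of type $\III_1$ if
and only if $\Gamma$ is ergodic on $J^1(T_U)$. For $k\geq1$, ergodicity on
$J^k(T_U)$ makes $\WW_k(U)$ a factor of type $\II_\infty$. Finally, $J^k(T_U)$
splits canonically into a dissipative part, where the algebra is of type I, and
a conservative part. For every measurable subset $W$ of the conservative part,
the orbit of almost every point of $W$ meets $W$ in an infinite set.

\subsection{Words and distortion}

Given $\ell>0$, compactness of $M$ provides $\varepsilon>0$ and a finite set of
elements of $\Gamma$, which we call \emph{letters}, with the following
properties. Each letter $g$ has a compact \emph{core}, and is defined on the
$\varepsilon$-neighbourhood of its core, where $\log g'$ and all its derivatives
are bounded. The holonomy along a leafwise path of length at most $\ell$ from
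$y$ to $\tilde y$ is the germ at $x(y)$ of a letter whose core contains $x(y)$.
A \emph{word at $x$} is a composition $h=g_n\cdots g_1$ of letters such that
$h_i(x)$ lies in the core of $g_{i+1}$ for each $i<n$. Here
$h_i=g_i\cdots g_1$ and $h_0=\id$. The chain rule gives
\begin{equation}\label{schw}
Sh=\sum_{i<n}(Sg_{i+1}\circ h_i)\,(h_i')^2 .
\end{equation}

\begin{defn}
A family of embeddings $\varphi$ of a compact interval $I$ into $\RB$ is
\textbf{controlled} if the functions $N\varphi$ form a bounded subset of
$C^\infty(I)$. The \textbf{scale} of $\varphi$ is $|\varphi(I)|$.
\end{defn}

After affine normalisation of the images, a controlled family is relatively
compact in the space of embeddings. The next lemma is the classical distortion
estimate.

\begin{lemma}\label{distortion}
There is $\delta_0>0$ with the following property. If $h=g_n\cdots g_1$ is a
word at $x$ and $\rho\sum_{i<n}h_i'(x)\leq\delta_0$, then every $h_i$ is defined
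on $[x-\rho,x+\rho]$ and satisfies $\frac12\leq h_i'/h_i'(x)\leq2$ there. The
maps $s\mapsto h(x+\rho s)$, for all such $h$, $x$ and $\rho$, form a controlled
family on $[-1,1]$.
\end{lemma}

\begin{proof}
Put $H_i(s)=h_i(x+\rho s)$ and $\rho_i=\rho h_i'(x)$. Then
\[
\log\frac{H_i'(s)}{\rho_i}
=\sum_{j<i}\big(\log g_{j+1}'(H_j(s))-\log g_{j+1}'(H_j(0))\big).
\]
Suppose that $H_j'\leq2\rho_j$ for $j<i$. If $2\delta_0<\varepsilon$, then $H_i$
is defined, and the sum is at most a constant times $\delta_0$. For small
$\delta_0$ the first assertion follows by induction on $i$. Next suppose that
the derivatives of $H_j$ of orders $1,\dots,k$ are $O(\rho_j)$, uniformly in
$j$. Then the derivatives of the sum up to order $k$ are
$O(\sum_{j<n}\rho_j)=O(1)$, so $H_i^{(k+1)}=O(\rho_i)$. Induction on $k$ gives
the second assertion.
\end{proof}

\subsection{Approximable vector fields}

\begin{defn}
A smooth vector field $\xi$ on an open interval $V\subset T$ is
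\textbf{approximable} if, whenever its flow is defined up to time $t$ on a
compact interval $V'\subset V$, the map $\exp(t\xi)|_{V'}$ is a
$C^\infty$-limit of elements of $\Gamma$.
\end{defn}

We will use the convergence of Euler's method in the following form. If
$e_n>0$ tend to $0$ and $(G_n-\id)/e_n\to\xi$ in $C^\infty_{loc}(V)$, then
\begin{equation}\label{euler}
G_n^{\lfloor t/e_n\rfloor}\longrightarrow\exp(t\xi)
\end{equation}
in $C^\infty$ on every compact interval where the flow is defined up to time
$t$. Applied to products and commutators of flows, this shows that the
approximable fields on $V$ form a Lie algebra. This algebra is closed in
$C^\infty_{loc}(V)$, because flows depend continuously on vector fields.
Approximability is preserved by restriction and by pullback under elements of
$\Gamma$.

\section{Construction of the ergodic components}

\subsection{Two volume preserving flows}

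Let $\beta$ be a closed $(d-3)$-form. Define vector fields $X$ and $Y$ on $M$ by
\[
\iota_X\vol=d\eta\wedge\beta,\qquad \iota_Y\vol=d\omega\wedge\beta .
\]
Both right hand sides are closed, so both flows preserve $\vol$. Wedging with
$\omega$, $\eta$ and $\zeta$ gives
\begin{equation}\label{XY}
\omega(X)=\omega(Y)=\zeta(X)=\eta(Y)=0,\qquad
\eta(X)\vol=\eta\wedge d\eta\wedge\beta=\zeta(Y)\vol .
\end{equation}
In particular $X$ and $Y$ are tangent to the leaves. Let $\lambda$ be the
Birkhoff average of $\eta(X)$ along $X$, and $\kappa$ that of $\zeta(Y)$ along
$Y$. For every saturated Borel set $E$ we then have
\begin{equation}\label{birkhoff}
\int_E\lambda\,\vol=\int_E\eta\wedge d\eta\wedge\beta=\int_E\kappa\,\vol .
\end{equation}
We choose the letters with $\ell$ larger than the lengths of $X$ and $Y$.

\subsection{Contractions along the first flow}\label{contr}

Let $\theta$ be the time-one map of $X$. For $n\in\ZB$, let $u_n(y)$ be the
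logarithm of the derivative at $x(y)$ of the holonomy along the orbit from $y$
to $\theta^ny$. The function $u_1$ is bounded. By \eqref{hol1},
$u_n/n\to\lambda$ almost everywhere as $n\to\pm\infty$. Choose measurably a
letter $g_y$ representing the holonomy from $y$ to $\theta^{-1}y$, and define
words
\[
\varphi_{y,n}=g_{\theta^{-(n-1)}y}\cdots g_{\theta^{-1}y}\,g_y,\qquad
\psi_{y,n}=\varphi_{\theta^ny,\,n}\qquad(n\geq0).
\]

Suppose that $\lambda\neq0$ on a set $E$ of positive measure. Replacing $\beta$
by $-\beta$ if necessary, we find a Borel set $B\subset E$ of positive measure
and constants $C_0,\lambda_0>0$ such that
\begin{equation}\label{pesin}
u_{-n}(y)\leq C_0-\lambda_0n\qquad(y\in B,\ n\geq0).
\end{equation}
By Lemma \ref{distortion} we can shrink $B$ and choose a compact interval
$I\subset T$ such that $x(B)$ lies in the middle third of $I$, and such that
\emph{the maps $\varphi_{y,n}$ with $y\in B$ and $n\geq0$ form a controlled
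family on $I$}. We write $I^\circ$ for the interior of $I$. If
$\theta^ny\in B$, then $\psi_{y,n}$ belongs to this family, sends
$x(\theta^ny)$ to $x(y)$, and has scale comparable to $e^{-u_n(y)}$.

We need to know which scales occur. Call a set $L\subset\RB$ \emph{thick} if the
lower density in $[0,\infty)$ of its $R$-neighbourhood tends to $1$ as
$R\to\infty$. For $B'\subset B$ put
\[
L^+(y,B')=\{u_n(y):n\geq0,\ \theta^ny\in B'\},\qquad
L^-(y,B')=\{-u_{-n}(y):n\geq0,\ \theta^{-n}y\in B'\}.
\]

\begin{lemma}\label{thick}
For every Borel set $B'\subset B$ and almost every $y\in B'$, both sets
$L^\pm(y,B')$ are thick.
\end{lemma}

\begin{proof}
Call $n$ exceptional if $\theta^ny\notin\bigcup_{|i|\leq k}\theta^iB'$. These
unions increase to an invariant set containing $B'$. By Birkhoff's theorem, for
almost every $y\in B'$ the frequency $f_k$ of exceptional $n$ tends to $0$ as
$k\to\infty$. Let $C=\sup|u_1|$. For large $\tau$, each $t\in[0,\tau]$ is within
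$C$ of some $u_n(y)$ with $0\leq n\leq2\tau/\lambda(y)$. If $n\geq k$ is not
exceptional, then $t$ is within $C(k+1)$ of $L^+(y,B')$. The remaining $t$ have
upper density at most $4Cf_k/\lambda(y)$. The proof for $L^-$ is the same.
\end{proof}

\begin{defn}
A point $x\in T$ is \textbf{conical} if there are $\varphi_k\in\Gamma$, defined
on $I$, with $x\in\varphi_k(I)$ and with scales $r_k\to0$, such that
$(\varphi_k-x)/r_k$ converges in $C^\infty(I)$ to an embedding $\sigma$.
\end{defn}

The set of conical points is $\Gamma$-invariant, and contains $x(y)$ for almost
every $y\in B$. Note that if $x$ is conical and is a density point of a set $D$,
then $|I\setminus\varphi_k^{-1}(D)|\to0$.

\begin{prop}\label{ergodic}
The saturation $U$ of $I^\circ$ is open and ergodic, and almost every point of
$T_U$ is conical. There is a countable family of disjoint open ergodic saturated
sets, independent of $\beta$, outside of which $\lambda=0$ almost everywhere for
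every $\beta$.
\end{prop}

\begin{proof}
Let $D\subset T$ be measurable and invariant. Replacing $D$ by its complement if
necessary, we may assume that $B\cap x^{-1}(D)$ has positive measure. Then $D$
has a conical density point. Since $\varphi_k^{-1}(D)=D\cap I$, the set $D$ is
conull in $I$, and hence in $T_U$. This proves the first statement.

Two open ergodic saturated sets are either disjoint or equal almost everywhere.
By the Lindel\"of property each is therefore contained in a maximal one. The
maximal ones are disjoint, so there are countably many. If $\lambda\neq0$ on a
set $E$ of positive measure outside their union, the construction above would
give an open ergodic saturated set containing $B\subset E$, a contradiction.
\end{proof}

\subsection{Level words along the second flow}

For $A\geq1$, call a word $h$ at $x$ \emph{$A$-level} if
$A^{-1}\leq h_i'(x)\leq A$ for all $i$.

\begin{lemma}\label{level}
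Let $U$ be an open ergodic saturated set with
$\int_U\eta\wedge d\eta\wedge\beta\neq0$.
\begin{enumerate}
\item For almost every $y\in U$ there is $A$ such that, for every $n$, the
$A$-level words at $x(y)$ of length at most $n$ have at least $n+1$ distinct
2-jets at $x(y)$.
\item No open interval of $T_U$ has a coordinate in which all elements of
$\Gamma$ between its subintervals are affine.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{birkhoff}, $\kappa(y)\neq0$ on a subset of $U$ of positive measure.
For such $y$ let $h_n$ be the word which follows the $Y$-orbit of $y$ for time
$n$. Since $\eta(Y)=0$, Equation \eqref{hol1} shows that these words are all
$A$-level for some $A$. Equation \eqref{hol2} shows that
$|Nh_n(x(y))|\to\infty$.

Thus the $A$-level words at $x(y)$ have infinitely many 2-jets. After increasing
$A$, this property passes to any given point of the same leaf. By ergodicity it
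holds for almost every $y\in U$. Let $\mathcal J_n$ be the set of 2-jets,
including their target points, of the $A$-level words of length at most $n$.
Whether a letter can be appended to a level word, and the resulting 2-jet,
depend only on the 2-jet of that word. So $\mathcal J_{n+1}=\mathcal J_n$ would
force $\bigcup_k\mathcal J_k=\mathcal J_n$ to be finite. Hence the
$\mathcal J_n$ increase strictly, which proves (1).

A coordinate as in (2) would define an invariant affine structure on the
saturation of the interval, which is conull in $T_U$. We would obtain a
measurable function $a$ with $N\gamma=a-(a\circ\gamma)\gamma'$ for
$\gamma\in\Gamma$. By Poincar\'e recurrence for $Y$, the sequence $Nh_n(x(y))$
would have a bounded subsequence for almost every $y\in U$. This is a
contradiction.
\end{proof}

\section{The structure theorem}

We can now state our main result.

\begin{thm}\label{main}
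Let $\FF$ be a smooth, transversely oriented foliation of codimension 1 on a
closed oriented manifold $M$. There is a finite or countable family of disjoint
open saturated sets $U_i$ such that
\begin{equation}\label{sum}
\int_M\eta\wedge d\eta\wedge\beta=\sum_i\int_{U_i}\eta\wedge d\eta\wedge\beta
\end{equation}
for every closed $(d-3)$-form $\beta$, and such that each $\WW_0(U_i)$ is a
factor of type $\III_1$. In particular, if $GV\neq0$, then $\WW_0(M)$ has a
direct summand which is a factor of type $\III_1$.

Each $U=U_i$ is the saturation of an open interval $I^\circ\subset T$ for which
exactly one of the following holds.
\begin{enumerate}
\item[(i)] In some coordinate $s$, all holonomy maps between subintervals of
$I^\circ$ are M\"obius, and no nonzero vector field on $I^\circ$ is
approximable. The algebra $\WW_2(U)$ is of type $\mathrm I$.
\item[(ii)] In some coordinate $s$, all holonomy maps between subintervals of
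$I^\circ$ are M\"obius, and the approximable fields are spanned by
$\partial_s$, $s\partial_s$ and $s^2\partial_s$. The algebra $\WW_2(U)$ is a
factor of type $\II_\infty$.
\item[(iii)] Every embedding of a compact subinterval of $I^\circ$ into
$I^\circ$ is a $C^\infty$-limit of holonomy maps. The algebra $\WW_k(U)$ is a
factor of type $\II_\infty$ for every $k\geq1$.
\end{enumerate}
In case (ii) for $k=2$, and in case (iii) for all $k\geq1$, every
$\Gamma$-invariant Radon measure on $J^k(T_U)$ is a multiple of the volume.
\end{thm}

The proof occupies the rest of this section. Fix a maximal open ergodic
saturated set and a closed form $\beta$ such that the integral of
$\eta\wedge d\eta\wedge\beta$ over this set is nonzero. By \eqref{birkhoff} we
can carry out the construction of Section \ref{contr} inside it. This gives $B$
and $I$, and the saturation $U$ of $I^\circ$ is conull in the original set. We
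keep $B$, $I$ and $U$ fixed from now on.

\subsection{The flow of weights}

\begin{prop}\label{typeIII}
The action of $\Gamma$ on $J^1(T_U)$ is ergodic.
\end{prop}

\begin{proof}
Let $f(x,c)$ be bounded and invariant. It suffices to show that $f$ does not
depend on $c$. After convolution in $c$ we may assume that the functions
$f(x,\cdot)$ are uniformly Lipschitz. Almost every $x\in T_U$ is conical and is
a Lebesgue point of $f(\cdot,c)$ for all rational $c$. Fix such an $x$, with its
maps $\varphi_k$ and $\sigma$. Then $f(\varphi_k(s),c)\to f(x,c)$ in measure in
$s\in I$, locally uniformly in $c$.

Let $\gamma\in\Gamma$ map one subinterval of $I^\circ$ to another. Invariance of
$f$ under $\varphi_k\gamma\varphi_k^{-1}$ reads
\[
f\big(\varphi_k(\gamma s),\,c+t_k(s)\big)=f(\varphi_k(s),c),\qquad
t_k(s)=\log\frac{(\varphi_k\gamma)'(s)}{\varphi_k'(s)} .
\]
The functions $t_k$ converge to $t=\log((\sigma\gamma)'/\sigma')$. Hence $t(s)$
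is a period of $f(x,\cdot)$ for almost every $s$, and by continuity for every
$s$. By Lemma \ref{level}(2) we can choose $\gamma$ so that $t$ is not constant.
Then $f(x,\cdot)$ has an interval of periods, and so is constant.
\end{proof}

\subsection{The case of a nonzero approximable field}

Let $\mathfrak g$ be the Lie algebra of approximable vector fields on $I^\circ$.

\begin{prop}\label{lie}
If $\mathfrak g\neq0$, then either $\mathfrak g$ contains every smooth vector
field on $I^\circ$, or there is a coordinate $s$ in which
$\mathfrak g=\langle\partial_s,s\partial_s,s^2\partial_s\rangle$ and all
elements of $\Gamma$ between subintervals of $I^\circ$ are M\"obius.
\end{prop}

\begin{proof}
Let $O_j$ be the set of $x\in T_U$ at which every $j$-jet of a vector field is
attained by an approximable field defined near $x$. Each $O_j$ is open and
invariant, and $O_0\neq\emptyset$. The bracket of fields vanishing to orders
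exactly $2$ and $k\geq3$ vanishes to order exactly $k+1$. Hence $O_j=O_3$ for
all $j\geq3$.

Suppose that $O_j\neq\emptyset$, and choose a conical point $x\in O_j$, with its
$\varphi_k$, $r_k$ and $\sigma$. For $i\leq j$ take an approximable field
$\xi=((z-x)^i+O((z-x)^{i+1}))\partial_z$ near $x$. Use $s=\sigma$ as coordinate
on $I$. The pullback of $r_k^{1-i}\xi$ by $\varphi_k$ converges in $C^\infty(I)$
to $s^i\partial_s$, which therefore lies in $\mathfrak g$. If
$O_3\neq\emptyset$, then $\mathfrak g$ contains all polynomial fields in one
such coordinate, and being closed it contains all smooth fields.

Otherwise let $j\leq2$ be maximal with $O_j\neq\emptyset$, so that
$I^\circ\subset O_j$. Take an approximable field on a subinterval of $I^\circ$,
and subtract its Taylor polynomial of degree $j$ at any point. Since $O_{j+1}$
is empty, the derivative of order $j+1$ must vanish at that point. So the
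approximable fields on any subinterval are exactly the polynomial fields of
degree at most $j$, and every element of $\Gamma$ between subintervals
normalises this algebra. For $j=0$ or $j=1$ such an element preserves
$\RB\partial_s$, which is respectively the algebra or its derived algebra. It is
then affine, contradicting Lemma \ref{level}(2). Thus $j=2$, and the local
diffeomorphisms normalising
$\langle\partial_s,s\partial_s,s^2\partial_s\rangle$ are the M\"obius maps.
\end{proof}

\subsection{The discrete case}

Throughout this subsection we assume that $\mathfrak g=0$. A smooth holonomy map
can be the identity on only part of its domain, so we first establish a form of
discreteness along a set of positive measure.

A thick set meets $[0.6t,0.9t]$ for all large $t$. By Lemma \ref{thick} there
are $t_0$ and a set $B_0\subset B$ of positive measure such that $L^+(y,B)$
meets $[0.6t,0.9t]$ whenever $y\in B_0$ and $t\geq t_0$. We may take $B_0$
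compact with $x$ continuous on it. Let $K\subset x(B_0)$ be the support of
$x_*(\vol|_{B_0})$. Then $K$ is a compact subset of $I^\circ$ without isolated
points, and $B\cap x^{-1}(K)$ has positive measure.

\begin{lemma}\label{discrete}
Suppose that $\gamma_n\in\Gamma$ converge to the identity in
$C^\infty_{loc}(V)$, where $V$ is an open interval, and let $V'\subset V$ be
compact. For all large $n$, the map $\gamma_n$ has the same $\infty$-jet as the
identity at every point of $K\cap V'$.
\end{lemma}

\begin{proof}
Since $K$ has no isolated points and $V'$ can be enlarged, it suffices to show
that $\gamma_n$ eventually fixes $K\cap V'$ pointwise. Otherwise, along a
subsequence, there are $x_n\in K\cap V'$ with
$d_n=|\gamma_n(x_n)-x_n|>0$. Apply the defining property of $B_0$ with
$t=-\log d_n$. We obtain maps $\psi_n$ in our controlled family, with
$x_n\in\psi_n(I)$, whose scales satisfy
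\[
C^{-1}d_n^{\,0.9}\leq r_n\leq Cd_n^{\,0.6}.
\]
In $C^\infty_{loc}(\RB)$ we have
\[
G_n(s):=\frac{\gamma_n(x_n+r_ns)-x_n}{r_n}=s+a_n+b_ns+O(r_n),
\]
where $|a_n|=d_n/r_n\to0$ and $b_n=\gamma_n'(x_n)-1\to0$. Put
$e_n=|a_n|+|b_n|$. Then $r_n/e_n\leq r_n^2/d_n\to0$. Along a further
subsequence, $(G_n-\id)/e_n$ therefore converges to a nonzero affine vector
field $\xi$, and $(\psi_n-x_n)/r_n$ converges to an embedding $\sigma$. By
\eqref{euler}, the elements
$\psi_n^{-1}\gamma_n^{\lfloor t/e_n\rfloor}\psi_n$ of $\Gamma$ converge to the
flow of the pullback of $\xi$ by $\sigma$. This contradicts $\mathfrak g=0$.
\end{proof}

Say that two embeddings of $I$ \emph{agree along $K$} if they have the same
$\infty$-jet at every point of $K$.

\begin{lemma}\label{count}
Let $\mathcal H\subset\Gamma$ be a controlled family on $I$, and let $A\geq1$.
There is a constant $C$ with the following property. For every interval
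$Q\subset\RB$ of length $r\leq1$, the members of $\mathcal H$ whose scale lies
in $[r/A,Ar]$ and whose image meets $Q$ fall into at most $C$ classes under
agreement along $K$. Without the condition involving $Q$, they fall into
$O(1/r)$ classes.
\end{lemma}

\begin{proof}
Compose these maps with the affine map taking $Q$ to $[0,1]$. The results lie in
a compact metrisable set of embeddings which is independent of $Q$ and $r$. If
there were no bound, we could find pairs $\varphi_n,\tilde\varphi_n$ which do
not agree along $K$ and whose normalisations have the same limit. Then
$\varphi_n^{-1}\tilde\varphi_n\to\id$ in $C^\infty_{loc}(I^\circ)$, contradicting
Lemma \ref{discrete}. For the last statement, cover $T$ by $O(1/r)$ intervals of
length $r$.
\end{proof}

For $y\in B$, Equations \eqref{schw} and \eqref{pesin} show that the limit
\[
P_y=\lim_{n\to\infty}S\varphi_{y,n}
\]
exists uniformly on $I$. Suppose that $\theta^ny\in B$ and that
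$\psi_{y,n}(I)\subset I$, as is the case when the scale is small. The identity
$\varphi_{\theta^ny,n+l}=\varphi_{y,l}\psi_{y,n}$ then gives
\begin{equation}\label{equiv}
P_{\theta^ny}=\psi_{y,n}^*P_y .
\end{equation}
The next lemma is the central step, and is where the two flows are played against
each other.

\begin{lemma}\label{finite}
There is a set $B_3\subset B\cap x^{-1}(K)$ of positive measure on which
$P_y|_K$ is independent of $y$.
\end{lemma}

\begin{proof}
Choose $B_1\subset B\cap x^{-1}(K)$ of positive measure on which Lemma
\ref{level}(1) holds with a single $A$. By Lemma \ref{thick} there are $R$ and a
set $B_2\subset B_1$ of positive measure such that, for $y\in B_2$, the
$R$-neighbourhood of $L^-(y,B_1)$ has lower density greater than $1/2$. We show
that $P_y|_K$ takes only finitely many values on $B_2$.

Let $y_1,\dots,y_m\in B_2$ give distinct values. All constants below are
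independent of $m$. By averaging, there are arbitrarily large $t$ which lie
within $R$ of $L^-(y_a,B_1)$ for at least $m/2$ indices $a$. Put $r=e^{-t}$. For
each of these indices we have a map $\varphi_a=\varphi_{y_a,n_a}$ whose scale
$r_a$ is comparable to $r$, and which sends $x(y_a)$ to a point
$x_a\in x(B_1)$. As $t\to\infty$ we have $n_a\to\infty$, and so
$S\varphi_a\to P_{y_a}$.

Consider the $A$-level words $h$ at $x_a$ of length at most $\delta_0/(Ar_a)$.
By Lemma \ref{distortion} with $\rho=r_a$, they are defined on $\varphi_a(I)$.
The compositions $h\varphi_a$ lie in one fixed controlled family, and have
scales comparable to $r$. By Lemma \ref{level}(1), for each $a$ they have at
least $\delta_0/(Ar_a)$ distinct 2-jets at the point $x(y_a)\in K$.

On the other hand, the sum \eqref{schw} for $h$ has $O(1/r)$ bounded terms.
Hence
\[
S(h\varphi_a)-S\varphi_a=(Sh\circ\varphi_a)(\varphi_a')^2
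=O(r^{-1}\cdot r^2)=O(r)
\]
uniformly on $I$. For large $t$, compositions belonging to different indices $a$
therefore have different Schwarzian derivatives on $K$. Altogether we have at
least a constant times $m/r$ maps, no two of which agree along $K$. Lemma
\ref{count} now bounds $m$.
\end{proof}

Write $P$ for the common value of $P_y|_K$, $y\in B_3$. It is a bounded function
on $K$.

\begin{prop}\label{projective}
There is a coordinate on $I$ in which all elements of $\Gamma$ between
subintervals of $I^\circ$ are M\"obius.
\end{prop}

\begin{proof}
By Lemma \ref{thick} there is a compact set $B_3'\subset B_3$ of positive
measure, with $x$ continuous on it, such that $L^+(y,B_3)$ is thick for all
$y\in B_3'$. Put $D=x(B_3')$. We claim that
\begin{equation}\label{inv}
(\gamma^*P)(x)=P(x)\quad\text{whenever $\gamma\in\Gamma$ and $x,\gamma(x)\in D$.}
\end{equation}

Write $x=x(y)$ and $\gamma(x)=x(\tilde y)$ with $y,\tilde y\in B_3'$. The
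function $F=P_y-\gamma^*P_{\tilde y}$ is continuous near $x$, and we must show
that $F(x)=0$. By thickness there are $n_k,\tilde n_k\to\infty$ such that
$y_k=\theta^{n_k}y$ and $\tilde y_k=\theta^{\tilde n_k}\tilde y$ lie in $B_3$,
and such that $\psi_k=\psi_{y,n_k}$ and
$\tilde\psi_k=\psi_{\tilde y,\tilde n_k}$ have comparable scales tending to $0$.
The map
\[
\gamma_k=\tilde\psi_k^{-1}\gamma\,\psi_k
\]
sends $z_k=x(y_k)\in K$ to $x(\tilde y_k)\in K$. It is defined on a
neighbourhood of $z_k$ of fixed radius, on which $\log\gamma_k'$ and all its
derivatives are bounded independently of $k$. Passing to a subsequence, we may
assume that $z_k$ converges, and that $\gamma_k$ converges to an embedding near
the limit point. Lemma \ref{discrete}, applied to the maps
$\gamma_l^{-1}\gamma_k$, shows that $\gamma_k$ and $\gamma_l$ have the same jet
at $z_k$ for all large $k$ and $l$.

By \eqref{equiv},
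\[
P_{y_l}-\gamma_l^*P_{\tilde y_l}=(F\circ\psi_l)(\psi_l')^2 .
\]
Fix a large $k$ and evaluate at $z_k$. Both $z_k$ and
$\gamma_l(z_k)=\gamma_k(z_k)$ lie in $K$. So for $l\geq k$ the left hand side
equals $P(z_k)-(\gamma_k^*P)(z_k)$, independently of $l$. The right hand side
tends to $0$ as $l\to\infty$, and equals $F(x)\psi_k'(z_k)^2$ when $l=k$. This
proves \eqref{inv}.

Now take a conical density point of $D$, with its maps $\varphi_k$ and $\sigma$.
Let $\gamma\in\Gamma$ map a subinterval $V$ of $I^\circ$ into $I^\circ$. Outside
a subset of $V$ whose measure tends to $0$, both $\varphi_k(s)$ and
$\varphi_k(\gamma s)$ lie in $D$. At such $s$, Equation \eqref{inv} for
$\varphi_k\gamma\varphi_k^{-1}$ gives
$((\varphi_k\gamma)^*P)(s)=(\varphi_k^*P)(s)$. Since $P$ is bounded and
$\varphi_k'\to0$, we obtain $S(\sigma\gamma)=S\sigma$ almost everywhere on $V$,
and hence everywhere. Thus $\sigma\gamma\sigma^{-1}$ is M\"obius.
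\end{proof}

It remains to determine the algebra of $J^2$.

\begin{prop}\label{typeI}
The action of $\Gamma$ on $J^2(T_U)$ is dissipative.
\end{prop}

\begin{proof}
The conservative part is invariant under $\Gamma$, and also under the fibrewise
transitive group which commutes with \eqref{action}. By ergodicity of $U$ it is
null or conull. Suppose that it is conull.

Define $\Pi:M\times\RB\to J^2(T)$ by $\Pi(y,c)=(x(y),c,b(y))$. Since
$\zeta(X)=0$, Equation \eqref{hol2} gives
\begin{equation}\label{intertwine}
\psi_{y,n}^{-1}\cdot\Pi(y,c)=\Pi\big(\theta^ny,\,c+u_n(y)\big).
\end{equation}
By \eqref{pesin} we have $X\neq0$ on $B$, so $db\wedge dx=d\eta\neq0$ there. The
image of $\vol|_B$ under $(x,b)$ is therefore absolutely continuous. Choose
$B_4\subset B\cap x^{-1}(K)$ of positive measure such that the image of
$\vol|_{B_4}$ has density at most some $C_1$. Choose $R$ and $B_5\subset B_4$ of
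positive measure such that the $R$-neighbourhood of $L^+(y,B_4)$ has lower
density greater than $1/2$ for $y\in B_5$. Finally choose a set
$W\subset J^2(T_U)$ of finite positive measure on which the image under $\Pi$ of
the measure on $B_5\times[0,1]$ has density at least some $c_1>0$. On $W$ we
have $0\leq c\leq1$.

Let $m\geq1$. By conservativity there are a compact set $W'\subset W$ of
positive measure and $\gamma_1,\dots,\gamma_m\in\Gamma$ such that the
$\gamma_aW'$ are disjoint subsets of $W$. The preimage $\Omega$ of their union
in $B_5\times[0,1]$ has measure at least $c_1m|W'|$. By Fatou's lemma there are
arbitrarily large $t$ such that, on a subset $\Omega_t$ of at least half the
measure of $\Omega$, we can choose $n=n(y)$ measurably with $\theta^ny\in B_4$
and $|u_n(y)-t|\leq R$. The map
\[
\Psi:\Omega_t\to B_4\times\RB,\qquad \Psi(y,c)=(\theta^ny,\,c+u_n(y))
\]
is piecewise measure preserving. If two points have the same image, their first
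coordinates are $y$ and $\theta^{-l}y$ for some $l\geq0$ with
$|u_{-l}(y)|\leq2R$. By \eqref{pesin}, $\Psi$ is at most $C_2$-to-one, with
$C_2$ independent of $m$ and $t$. Consequently
\begin{equation}\label{lower}
|\Pi\Psi(\Omega_t)|\geq\frac{c_1m}{2C_1C_2}\,|W'| .
\end{equation}

By \eqref{intertwine}, every point of $\Pi\Psi(\Omega_t)$ lies over $K$ and has
the form $\varphi^{-1}w$, with $w\in W'$ and
$\varphi=\gamma_a^{-1}\psi_{y,n}$. For each $m$ take $t$ so large that all these
$\varphi$ are defined on $I$ and satisfy
$\|N\varphi-N\psi_{y,n}\|_{C^m}\leq1$. Then the maps $\varphi$, for all $m$
together, form a controlled family. At the base point of $w$ we have
$|\log\gamma_a'|\leq1$, because $w$ and $\gamma_aw$ both lie in $W$. So the
scales of the $\varphi$ are comparable to $e^{-t}$, uniformly in $m$. By Lemma
\ref{count}, each point of $T$ belongs to $\varphi(K)$ for at most $C_3$ classes
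of these maps under agreement along $K$, with $C_3$ independent of $m$. Every
$\varphi$ preserves the volume on $J^2$. Summing over one representative of each
class, we get $|\Pi\Psi(\Omega_t)|\leq C_3|W'|$. For large $m$ this contradicts
\eqref{lower}.
\end{proof}

\subsection{Proof of the structure theorem}

\begin{proof}[Proof of Theorem \ref{main}]
From the family in Proposition \ref{ergodic}, keep those sets over which
$\eta\wedge d\eta\wedge\beta$ has nonzero integral for some closed $\beta$.
Replace each by the conull open subset $U$ chosen at the start of this section.
Equation \eqref{sum} follows from \eqref{birkhoff}. If $GV\neq0$, the family is
nonempty by Poincar\'e duality. Proposition \ref{typeIII} says that $\WW_0(U)$
is a factor of type $\III_1$.

If $\mathfrak g=0$, Propositions \ref{projective} and \ref{typeI} give (i). If
$\mathfrak g\neq0$, Proposition \ref{lie} gives either the first sentence of
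(ii), or that every vector field on $I^\circ$ is approximable. In the latter
case, an embedding of a compact subinterval into $I^\circ$ extends to a
compactly supported diffeomorphism of $I^\circ$. This is the time-one map of a
time-dependent vector field, and so is a limit of compositions of flows. That
gives the first sentence of (iii). The three cases are distinguished by
$\mathfrak g$.

Let $k=2$ in case (ii), or $k\geq1$ in case (iii). A $\Gamma$-invariant Radon
measure on $J^k(T_U)$ is invariant under $C^\infty$-limits of elements of
$\Gamma$, and hence under the prolonged flows of $\mathfrak g$. These flows
preserve the volume, and their generators span the tangent space at every point
of the connected manifold $J^k(I^\circ)$. The density of the measure, as a
distribution, is therefore constant on $J^k(I^\circ)$. It is then constant on
$J^k(T_U)$, since every orbit meets $J^k(I^\circ)$. Applying this to the volume
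restricted to an invariant set gives ergodicity. Thus $\WW_k(U)$ is a factor of
type $\II_\infty$.
\end{proof}

\section{Relation with Connes' theorem and the spectral triple}

\subsection{Codimension 1}

Theorem \ref{main} shows that when $GV\neq0$, the invariant probability measure
in Connes' theorem can be taken to be a point mass. The statement is simplest
for minimal foliations, where the only nonempty open saturated set is $M$.

\begin{cor}\label{minimal}
Suppose that every leaf of $\FF$ is dense and that $GV\neq0$. Then $\WW_0(M)$ is
a factor of type $\III_1$. Either $\FF$ is transversely projective, or for every
$k\geq1$ the volume is, up to a scalar, the only invariant Radon measure on
$J^k(T)$. The second alternative holds whenever $GV$ lies outside a finite
subset of $H^3(M;\RB)$ depending only on $M$.
\end{cor}

\begin{proof}
In cases (i) and (ii), transporting the coordinate $s$ by holonomy gives a
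transverse projective structure on $M$. Brooks and Goldman proved that the
transversely projective foliations of a closed manifold have only finitely many
Godbillon-Vey classes \cite{bg}.
\end{proof}

The spectral triple of \cite{mr} is built from the convolution algebra of a
bundle $H^*$, identified there with $J^2$, and from the trace given by its
invariant volume. Suppose that almost every leaf has trivial holonomy. Then the
weak closure of this convolution algebra is $\WW_2(M)$, up to amplification. So
for a minimal foliation with $GV\neq0$, it is either of type I or a factor of
type $\II_\infty$. In the second case, which includes all such foliations that
are not transversely projective, the Godbillon-Vey trace is its only normal
semifinite trace up to a scalar.

All three cases of Theorem \ref{main} occur for suspensions of actions of closed
surface groups on the circle. A Fuchsian representation gives (i). A
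representation with dense image in $PSL(2,\RB)$ and nonzero Euler number gives
(ii). To obtain (iii) from the latter, add a handle whose two generators act by
the identity and by a diffeomorphism which is not M\"obius. This leaves the
Godbillon-Vey number unchanged, and destroys the only invariant projective
structure.

\subsection{Codimension 2}

The type $\III_1$ conclusion is special to codimension 1. The following example
is a variation on the constructions of Heitsch \cite{heitsch} and Rasmussen
\cite{rasmussen}.

\begin{prop}
For each $\mu\in(0,1)$ there is a smooth codimension 2 foliation of a closed
5-manifold, with nonzero Godbillon-Vey number, whose von Neumann algebra is a
direct sum of two factors of type $\III_\mu$.
\end{prop}

\begin{proof}
Let $\Lambda\subset SL(2,\RB)$ be a torsion-free cocompact lattice, and put
$Z=\Lambda\backslash SL(2,\RB)$. Let $\alpha$ and $\omega$ be the entries of the
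first column of $g^{-1}dg$. Then $d\omega=2\alpha\wedge\omega$,
$d\alpha\wedge\omega=0$, and $\alpha\wedge d\alpha$ is a volume form on $Z$.
Write $\mu=e^{-2L}$ and let
\[
E_{\pm}=(\mathbb H^2\times\RB^2\times\RB)/(\Lambda\times\ZB),
\]
where $\Lambda$ acts diagonally on the first two factors and $1\in\ZB$ acts on
the last two by $(v,z)\mapsto(e^{\pm L}v,z+1)$. Foliate $E_\pm$ by the level
sets of $v$. The group $\Lambda$ preserves area on $\RB^2$ and is ergodic there
\cite{moore}, while $\ZB$ scales area by powers of $\mu$. So the algebra of
$E_\pm$ is a factor of type $\III_\mu$.

Writing points of $\mathbb H^2\times(\RB^2\setminus0)$ as
$(g\cdot i,\,e^{s\pm Lz}ge_1)$ identifies $\{v\neq0\}$ with
$Z\times\RB\times S^1$. The foliation is given there by
$\omega=0$ and $ds+\alpha\pm L\,dz=0$. Choose a smooth odd function $\chi$ which
equals $1$ for $s\leq-1$, vanishes only at $0$, and is flat there. Put $l=L$ for
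$s<0$ and $l=-L$ for $s>0$. On $Z\times\RB\times S^1$ set
\[
\tilde\alpha=\alpha+l\,dz,\qquad
\Omega=e^{\rho(s)}(ds+\chi\tilde\alpha)\wedge\omega,\qquad
\eta=2\alpha+p\,\tilde\alpha,\qquad p=-\chi'-\rho'\chi,
\]
where $\rho$ is smooth and equals $-2|s|$ for $|s|\geq1$. By flatness $\Omega$
and $\eta$ are smooth, and differentiation gives $d\Omega=\eta\wedge\Omega$.
Reparametrising $s$ by a primitive of $1/\chi$ identifies the foliations on
$\{s<0\}$ and $\{s>0\}$ with those on $\{v\neq0\}\subset E_\pm$. Adding the two
zero sections produces a closed 5-manifold. Near them
$\Omega$ is $e^{-2lz}dv_1\wedge dv_2$ up to a constant factor, and
$\eta=-2l\,dz$, so both forms extend. Finally
\[
\eta\wedge(d\eta)^2=4l(2+p)\,\alpha\wedge dp\wedge dz\wedge d\alpha .
\]
The function $p$ runs from $-2$ to $0$ on $\{s<0\}$, and from $0$ to $-2$ on
$\{s>0\}$. The Godbillon-Vey number is therefore
$\pm16L\int_Z\alpha\wedge d\alpha\neq0$.
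\end{proof}

\section{Concluding remarks}

Theorem \ref{main} determines the type of the factors $\WW_0(U)$, but not their
isomorphism class. In particular we have not decided whether the factor in case
(iii) can be injective. Nor have we shown that in case (i) the projective
holonomy group is a lattice, since our discreteness concerns the pseudogroup
rather than the group obtained by developing it.

Outside the sets $U_i$ the theorem says nothing about the foliation. It also
uses smoothness in an essential way: the discrete case rests on the Schwarzian
derivative, whereas $GV$ is defined for foliations of class $C^2$.

\end{document}
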